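\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsthm,enumitem,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\ddbar}{\sqrt{-1}\partial\bar\partial}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}

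\begin{document}
\title{K\"ahler-Einstein Metrics and the Singularities of Normal Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a normal complex variety whose regular set carries a
K\"ahler-Einstein metric with bounded local potentials is log terminal,
answering a question of Hallgren-Sz\'ekelyhidi. A two-sided Ricci bound
suffices, and a lower bound alone gives singularities of klt type. We then
remove the assumption on the potentials as well. Any K\"ahler metric on the
regular set with a positive lower Ricci bound has locally finite volume, and
forces the variety to be of klt type. Any Ricci flat K\"ahler metric forces
it to be log canonical, and log terminal in dimensions up to three, but not
in dimension four.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal complex analytic variety of dimension $n\geq 2$, and let
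$\omega$ be a smooth K\"ahler-Einstein metric on its regular set $X^{\reg}$.
The theory of Eyssidieux-Guedj-Zeriahi~\cite{EGZ} studies such metrics through
a Monge-Amp\`ere equation that holds across the singular set. In order to use
it, one has to know beforehand that $X$ is log terminal, and in particular that
$K_X$ is $\QQ$-Cartier near each point. Hallgren-Sz\'ekelyhidi asked whether
this can be deduced from the existence of the metric.

\begin{question}[{\cite[Question 1.1]{HS}}]\label{question}
If $\omega$ has bounded local potentials, must $X$ be log terminal?
\end{question}

They proved this in \cite[Theorem 1.3]{HS} under three more hypotheses: that
$\omega$ locally dominates a smooth K\"ahler metric, that the metric completion
of $X^{\reg}$ is an RCD space, and that an $\epsilon$-regularity property
holds. As reported there, some of their results were found independently by
Sun-Wang-Zhang. More recently Hallgren-Zhang~\cite{HZ} proved log terminality
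for the singular shrinkers that arise from K\"ahler-Ricci flows. For compact
$X$, domination is now known by
Chen-Chiu-Hallgren-Sz\'ekelyhidi-T\^o-Tong~\cite{CCHSTT}, and the RCD property
by Guo-Song-Sturm~\cite{GSS}, but their statements on K\"ahler-Einstein metrics
take log terminality as a hypothesis. In the local setting domination can fail,
see Example~\ref{ex:domination}.

We answer Question~\ref{question} with no additional hypotheses, and with Ricci
bounds in place of the Einstein equation. We use the following terminology.

\begin{definition}
A K\"ahler metric $\omega$ on $X^{\reg}$ has bounded local potentials if each
$x\in X$ has a neighborhood $U$ such that $\omega=\ddbar u$ on $U^{\reg}$, with
$u$ bounded. It has finite volume near $x$ if $\int_{U^{\reg}}\omega^n<\infty$
for some neighborhood $U$ of $x$. The germ $(X,x)$ is of klt type if near $x$
there is an effective $\QQ$-divisor $\Delta$ such that $K_X+\Delta$ is
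$\QQ$-Cartier and $(X,\Delta)$ is Kawamata log terminal.
\end{definition}

Singularities of klt type are the log terminal singularities of
de~Fernex-Hacon~\cite{dFH}. They are rational (see \cite[Theorem 5.22]{KM98},
and \cite[Section 3]{Fuj1} for analytic spaces), and they are log terminal in
the usual sense exactly when $K_X$ is $\QQ$-Cartier. Our first theorem is as
follows.

\begin{thm}\label{thm:bounded}
Let $\omega$ be a K\"ahler metric on $X^{\reg}$ with bounded local potentials,
let $x\in X$, and let $A\geq 0$.
\begin{enumerate}
\item If $Rc(\omega)\geq -A\omega$ near $x$, then $(X,x)$ is of klt type.
\item If $-A\omega\leq Rc(\omega)\leq A\omega$ near $x$, then $(X,x)$ is
$\QQ$-Gorenstein and log terminal.
\end{enumerate}
Conversely, let $x$ be a point of a normal quasiprojective variety $X$. If
$(X,x)$ is of klt type, then the regular set of some neighborhood of $x$ has a
K\"ahler metric with a bounded potential and $Rc\geq 0$. If $(X,x)$ is log
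terminal, the metric can be chosen Ricci flat.
\end{thm}

Thus the two notions of singular K\"ahler-Einstein metric compared in \cite{HS}
always agree, and the hypothesis on the singularities can be dropped from
\cite[Corollary 1.2]{GSS}.

\begin{cor}\label{cor:EGZ}
Suppose that $Rc(\omega)=\lambda\omega$ on $X^{\reg}$, and that $\omega$ has
bounded local potentials. Then $X$ is log terminal, and $\omega$ is a singular
K\"ahler-Einstein metric in the sense of \cite{EGZ}. If in addition $X$ is
compact and $\omega$ lies in the class of a smooth K\"ahler form on $X$, then
the metric completion of $(X^{\reg},\omega)$ is a non-collapsed
$RCD(\lambda,2n)$ space homeomorphic to $X$.
\end{cor}

The hypothesis that remains in Theorem~\ref{thm:bounded} is the one on the
potentials. Our second theorem assumes nothing about the behavior of $\omega$
near the singular set, not even that local potentials exist.

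\begin{thm}\label{thm:free}
Let $\omega$ be any K\"ahler metric on $X^{\reg}$, and let $x\in X$.
\begin{enumerate}
\item If $Rc(\omega)\geq\lambda\omega$ with $\lambda>0$, then $\omega$ has
finite volume near $x$, and $(X,x)$ is of klt type. If moreover
$Rc(\omega)=\lambda\omega$, then $(X,x)$ is log terminal if and only if
$\omega$ has a potential near $x$, bounded or not.
\item If $Rc(\omega)=0$, then $(X,x)$ is $\QQ$-Gorenstein and log canonical. It
is log terminal if and only if $\omega$ has finite volume near $x$. Every log
canonical center has dimension at least two. In particular $X$ is log terminal
if $\dim X^{\sing}\leq 1$, as is always the case for $n\leq 3$.
\end{enumerate}
\end{thm}

\begin{rem}
These conclusions are sharp. With Einstein constant $\lambda>0$ the variety
need not be $\QQ$-Gorenstein. With $\lambda=0$ there is a four-dimensional
example with a two-dimensional log canonical center. With $\lambda<0$ there is
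no restriction at all, since every normal algebraic germ occurs.
\end{rem}

The proof of Theorem~\ref{thm:bounded} uses only the volume form of $\omega$,
viewed as a metric on $K_{X^{\reg}}^{-1}$. We obtain the boundary $\Delta$ by
combining Demailly's approximation method~\cite{Dem92} with the strong openness
theorem of Guan-Zhou~\cite{GZ}. An upper Ricci bound then makes $K_X$
numerically $\QQ$-Cartier, and on a rational singularity this implies that it
is $\QQ$-Cartier. In the algebraic setting this last principle is due to
Koll\'ar-Mori~\cite[(12.1.4)]{KM92} and
Boucksom-de~Fernex-Favre-Urbinati~\cite{BdFFU}.

The closest precedent for Theorem~\ref{thm:free}(i) that we know is
\cite[Proposition 3.8]{BBEGZ}, which treats K\"ahler-Einstein metrics when $X$
is projective and $-K_X$ is an ample $\QQ$-line bundle. Our proof is local. It
rests on a quantitative subharmonicity property of Bergman kernels, in the
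spirit of Berndtsson~\cite{Ber}, and on the twisting argument of
Berndtsson-Charpentier~\cite{BC}. Unlike Theorem~\ref{thm:bounded},
Theorem~\ref{thm:free} also uses Fujino's work \cite{Fuj1,Fuj2} on the minimal
model program for analytic spaces.

Section~\ref{sec:estimates} contains the integral estimates that we need. In
Section~\ref{sec:bounded} we characterize klt type and log terminal germs in
terms of volume forms, and deduce Theorem~\ref{thm:bounded}(i),(ii) and
Corollary~\ref{cor:EGZ}. Theorem~\ref{thm:free} is proved in
Section~\ref{sec:free}. In Section~\ref{sec:examples} we prove the converse in
Theorem~\ref{thm:bounded}, and give the examples.

\section{Integral estimates}\label{sec:estimates}

Throughout, $U$ is a connected Stein neighborhood of a point $x$ of a normal
variety, which we shrink as needed. By a resolution we mean a projective
resolution $\pi:Y\to U$, biholomorphic over $U^{\reg}$, such that
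$E=\pi^{-1}(U^{\sing})$ is a simple normal crossing divisor with finitely many
components $E_i$. Measures are extended by zero across the singular set.

By normality, holomorphic and plurisubharmonic (psh) functions on $U^{\reg}$
extend to $U$, see \cite{GR}. In particular psh functions on $U^{\reg}$ are
locally bounded above on $U$, and define psh functions on $Y$. The restriction
$\cO(U)\to\cO(U^{\reg})$ is a continuous bijection of Fr\'echet spaces, hence a
homeomorphism. So for a compact set $\cK\subset U$ and a volume form $\mu$ on
$U^{\reg}$ we have
\begin{equation}\label{eq:submean}
\sup_{\cK}|f|^2\leq C\int_U|f|^2\mu,\qquad f\in\cO(U).
\end{equation}

Volume forms are smooth and positive. In coordinates $y_j$ we put
$dy=dy_1\wedge\dots\wedge dy_n$ and $dV=\prod_j\ii dy_j\wedge d\bar y_j$. If
$\mu=e^{-\phi}dV$ we write $Rc(\mu)=\ddbar\phi$, so that
$Rc(\omega)=Rc(\omega^n)$. For a section $\tau=F\,dy^{\ell}$ of
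$K_{U^{\reg}}^{\ell}$, with $\ell\in\mathbb{Z}\setminus\{0\}$, we write
$|\tau|^{2/\ell}=|F|^{2/\ell}dV$. If $Rc(\mu)\geq0$ on $U^{\reg}$, $\ell\geq1$,
and $\tau\not\equiv0$ is holomorphic, then
\begin{equation}\label{eq:psi}
\mu=e^{-\psi}|\tau|^{2/\ell}\quad\text{with $\psi$ psh on $U$},
\end{equation}
because $\psi=\phi+\ell^{-1}\log|F|^2$ is psh on $U^{\reg}$. One possible
choice of $\tau$ is $\sigma=dz_1\wedge\dots\wedge dz_n\not\equiv0$, for
suitable bounded functions $z_j\in\cO(U)$.

\begin{lem}\label{lem:CLN}
Let $u\leq0$ be psh on $U$, and smooth outside a nowhere dense analytic set
$\Sigma\supset U^{\sing}$. For each compact $\cK\subset U$ there is $C$ such
that for all $\epsilon>0$,
\[
\int_{\cK\setminus\Sigma}e^{\epsilon u}(\ddbar u)^n\leq C\epsilon^{-n}.
\]
\end{lem}

\begin{proof}
Apply the Chern-Levine-Nirenberg inequality \cite[III.3]{DemBook} to
$\max(u,-s)$, in finitely many charts of $Y$ covering $\pi^{-1}(\cK)$. It shows
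that the mass of $(\ddbar u)^n$ on $(\cK\setminus\Sigma)\cap\{u>-s\}$ is at
most $Cs^n$. Now integrate against $\epsilon e^{-\epsilon s}ds$ over $s>0$.
\end{proof}

\begin{lem}\label{lem:open}
Let $\mu$ be any measure of the form \eqref{eq:psi}, with $\psi$ not
necessarily smooth.
\begin{enumerate}
\item The ideal sheaf $\cI(\mu)\subset\cO_U$ of germs $f$ for which $|f|^2\mu$
is locally finite is coherent.
\item If $f\in\cO(U)$, $|f|^2\mu$ is finite near a compact set $\cK$, and
$v\not\equiv-\infty$ is psh on $U$, then $|f|^2e^{-\kappa v}\mu$ is finite near
$\cK$ for all small $\kappa>0$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\tau/\sigma^\ell$ extends meromorphically to $U$, so locally on
$Y$ we have $\tau=(F/G)\,dy^\ell$ with $F,G$ holomorphic. Thus
$\mu=|F|^2e^{-\phi}dV$, where
\[
\phi=\psi+(1-\ell^{-1})\log|F|^2+\ell^{-1}\log|G|^2
\]
is psh. The multiplier ideal of $\phi$ is coherent by Nadel's theorem, and so
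is the sheaf of those $f\in\cO_Y$ for which $fF$ belongs to it. The direct
image of this sheaf is $\cI(\mu)$, which proves (i).

The strong openness theorem \cite{GZ} says that if $|fF|^2e^{-\phi}$ is
integrable near a point, then so is $|fF|^2e^{-p\phi}$ for some $p>1$. By
Skoda's theorem $e^{-cv}$ is integrable near that point for small $c>0$. Now
(ii) follows from H\"older's inequality and the compactness of
$\pi^{-1}(\cK)$.
\end{proof}

We will use H\"ormander's estimate in the following form.

\begin{lem}\label{lem:hormander}
Let $\Sigma\supset U^{\sing}$ be a nowhere dense analytic set. Let $\nu$ be a
volume form on $U\setminus\Sigma$ with $\Theta=Rc(\nu)>0$, which near each
point of $U^{\reg}$ is bounded below by a smooth volume form. If
$f\in C^\infty(U\setminus\Sigma)\cap L^2(\nu)$ is orthogonal to
$\cO(U)\cap L^2(\nu)$, then
\[
\int_U|f|^2\nu\leq\int_U|\bar\partial f|^2_{\Theta}\,\nu.
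\]
\end{lem}

\begin{proof}
We may assume that the right side is finite. Enlarge $\Sigma$ to the zero set
of a holomorphic function, so that $U\setminus\Sigma$ is a Stein manifold.
Regard functions as $(n,0)$-forms with values in $(K^{-1},\nu)$. By
\cite[Theorem VIII.6.1]{DemBook} there is $h$ with
$\bar\partial h=\bar\partial f$ and
$\int|h|^2\nu\leq\int|\bar\partial f|_\Theta^2\nu$. The holomorphic function
$f-h$ is locally $L^2$ on $U^{\reg}$, so it extends to $U^{\reg}$, and then to
$U$. It is therefore orthogonal to $f$, and $\|f\|\leq\|h\|$.
\end{proof}

The next lemma produces sections of $K^{-m}$. For $s=F\,dy^{-m}$ and
$\mu=e^{-\phi}dV$ we put $|s|_\mu^2=|F|^2e^{-m\phi}$, so that
$|s|^{-2/m}=|s|_\mu^{-2/m}\mu$.

\begin{lem}\label{lem:OT}
Let $\mu$ be a volume form on $U^{\reg}$ with $Rc(\mu)\geq0$, and write
$\mu=e^{-\psi}|\sigma|^2$. Let $m\geq1$, and let $t_1,\dots,t_r$ generate the
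coherent sheaf $\cO(-mK_X)$ near $x$. Then there is $c>0$ such that near $x$,
\[
\sum_i|t_i|_\mu^2\geq c\,e^{\psi}.
\]
\end{lem}

The constant may depend on $m$. What matters is that the power of $e^\psi$
does not.

\begin{proof}
Let $M\subset U^{\reg}$ be the complement of the zero set of a nonzero
holomorphic function vanishing on $U^{\sing}\cup\{\sigma=0\}$. Then $M$ is a
Stein manifold, and $z:M\to\CC^n$ is a local biholomorphism with bounded image.
Fix $p\in M$, and consider the function on the discrete set $z^{-1}(z(p))$
which is $1$ at $p$ and $0$ elsewhere. We extend it by $n$ applications of the
Ohsawa-Takegoshi theorem for hypersurfaces of Stein manifolds \cite{OT}, using
the bounded defining functions $z_j-z_j(p)$. This gives $f\in\cO(M)$ with
\[
f(p)=1,\qquad
\int_M|f|^2e^{-(m+1)\psi}|\sigma|^2\leq Ce^{-(m+1)\psi(p)},
\]
where $C$ is independent of $p$. The section $s=f\sigma^{-m}$ has
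$|s|_\mu^2=|f|^2e^{-m\psi}$, so the integral is $\|s\|^2:=\int|s|_\mu^2\,\mu$.
Hence $s$ extends holomorphically to $U^{\reg}$, and
\begin{equation}\label{eq:peak}
|s|_\mu^2(p)\geq C^{-1}e^{\psi(p)}\|s\|^2.
\end{equation}

Let $V\subset U$ be a Stein neighborhood of $x$ on which the $t_i$ generate,
and let $V'\Subset V$ be a smaller neighborhood. By Cartan's Theorem B the map
\[
\cO(V)^r\to H^0(V^{\reg},K^{-m}),\qquad (a_i)\mapsto\sum_i a_it_i,
\]
is surjective. It is continuous for the Fr\'echet topologies of locally uniform
convergence on $V$ and $V^{\reg}$, and so it is open. The norm $\|s\|$ controls
$s$ on compact subsets of $V^{\reg}$. Therefore we can write $s=\sum a_it_i$
with $\sup_{V'}|a_i|\leq C'\|s\|$, where $C'$ is independent of $s$. With
\eqref{eq:peak} this proves the inequality at all $p\in M\cap V'$, and by
continuity on the regular set of $V'$.
\end{proof}

\section{Metrics with bounded potentials}\label{sec:bounded}

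In this section we prove the following criterion, and deduce
Theorem~\ref{thm:bounded}(i),(ii) from it.

\begin{thm}\label{thm:volume}
Let $(X,x)$ be a normal analytic germ.
\begin{enumerate}
\item It is of klt type if and only if, for some neighborhood $U$, there is a
volume form $\mu$ on $U^{\reg}$ with finite mass and $Rc(\mu)\geq0$.
\item It is log terminal if and only if such a $\mu$ can be chosen with
$Rc(\mu)\leq\ddbar v$, for a bounded psh function $v$ on $U^{\reg}$.
\end{enumerate}
\end{thm}

Recall that a nonzero section $s\in H^0(U^{\reg},K^{-m})$ defines an effective
$\QQ$-divisor $\Delta=\frac1m\operatorname{div}(s)$ on $U$, with
$m(K_X+\Delta)$ trivial. Locally every effective $\QQ$-divisor $\Delta$ with
$K_X+\Delta$ $\QQ$-Cartier arises in this way. On a log resolution of the pair,
$|s|^{-2/m}$ is comparable to $\prod|y_i|^{2a_i}dV$, where the $a_i$ are the
discrepancies. So $(X,\Delta)$ is klt exactly when $|s|^{-2/m}$ is locally
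finite (see \cite[Section 6]{EGZ}).

\begin{proof}[Proof of Theorem~\ref{thm:volume}(i)]
Given $\mu$, write $\mu=e^{-\psi}|\sigma|^2$. By Lemma~\ref{lem:open}(ii) there
is $m\geq2$ such that $e^{-\psi/m}\mu$ is finite near $x$. By
Lemma~\ref{lem:OT}, for a small neighborhood $V$ of $x$ we have
\[
\int_V\Big(\sum_i|t_i|_\mu^2\Big)^{-1/m}\mu\leq C\int_Ve^{-\psi/m}\mu<\infty.
\]
For $a$ in the unit sphere $S\subset\CC^r$ let $s_a=\sum a_it_i$. By unitary
invariance, at each point
\[
\int_S|s_a|_\mu^{-2/m}\,da
=\Big(\int_S|a_1|^{-2/m}\,da\Big)\Big(\sum_i|t_i|_\mu^2\Big)^{-1/m},
\]
and the first factor is finite since $m\geq2$. By Fubini's theorem
$\int_V|s_a|^{-2/m}<\infty$ for almost every $a$. For such $a$ the pair
$(V,\frac1m\operatorname{div}(s_a))$ is klt.

Conversely suppose that $|s|^{-2/m}$ is finite near $x$, and let $t_i$ generate
$\cO(-mK_X)$. Then
\begin{equation}\label{eq:model}
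\mu=\Big(\sum_i|t_i|^2\Big)^{-1/m}
\end{equation}
is a volume form on the regular set, with $Rc(\mu)\geq0$ and
$\mu\leq C|s|^{-2/m}$ near $x$.
\end{proof}

For part (ii) we need two lemmas. We write $s_i$ for a local equation of $E_i$.

\begin{lem}\label{lem:numerical}
Let $\mu$ be a volume form on $U^{\reg}$ with $0\leq Rc(\mu)\leq\ddbar v$,
where $v$ is bounded and psh, and let $\pi:Y\to U$ be a resolution. There is a
real divisor $B=\sum b_iE_i$ such that $\mu$ is locally comparable to
$\prod|s_i|^{-2b_i}dV$ on $Y$, and $(K_Y+B)\cdot\Gamma=0$ for every compact
curve $\Gamma$ contracted by $\pi$.
\end{lem}

\begin{proof}
In a chart of $Y$ write $\sigma=J\,dy$. By \eqref{eq:psi} we have
$\mu=e^{-\phi}dV$, where $\phi=\psi-\log|J|^2$ and $\psi$ is psh. By Siu's
decomposition \cite[III.8]{DemBook}, the part of the current $\ddbar\psi$
carried by $E$ is $\sum c_i\ddbar\log|s_i|^2$, for constants $c_i$. Put
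\[
b_i=c_i-\operatorname{ord}_{E_i}J,\qquad
\phi_0=\phi-\sum_ib_i\log|s_i|^2.
\]
The current $\ddbar\phi_0$ has order zero, has no mass on $E$, and equals
$Rc(\mu)$ away from $E$. Hence $0\leq\ddbar\phi_0\leq\ddbar v$ on the whole
chart. So $\phi_0$ and $\phi_1=v-\phi_0$ both extend as psh functions. Their
sum is bounded, and so each is locally bounded. This gives the first claim.

The functions $\phi_0$ are the local weights of a metric on the
$\mathbb{R}$-line bundle $-(K_Y+B)$, and the $\phi_1$ are those of a metric on
$K_Y+B$. Being locally bounded, they pull back to subharmonic weights on the
normalization of $\Gamma$. Thus both bundles have nonnegative degree on
$\Gamma$.
\end{proof}

The second lemma is known (compare \cite[(12.1.4)]{KM92} and \cite{BdFFU}). We
include the short proof in the analytic setting.

\begin{lem}\label{lem:descent}
Let $q:Y\to W$ be a projective bimeromorphic morphism from a manifold, and
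suppose that $W$ has a rational singularity at $p$. If a line bundle $L$ on $Y$
has degree zero on every curve in $F=q^{-1}(p)$, then a positive power of $L$
is trivial over a neighborhood of $p$.
\end{lem}

\begin{proof}
On the projective scheme $F$, a numerically trivial line bundle has a power
which is algebraically equivalent to zero \cite[Theorem 9.6.3]{Kle}. So
$c_1(L^k|_F)=0$ in $H^2(F,\mathbb{Z})$ for some $k\geq1$. The exponential
sequence gives an exact sequence
\[
(R^1q_*\cO_Y)_p\to(R^1q_*\cO_Y^*)_p\to(R^2q_*\mathbb{Z})_p=H^2(F,\mathbb{Z}).
\]
The first term vanishes, so the germ of $L^k$ along $F$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}(ii)]
If $(X,x)$ is log terminal, take $\mu=|\tau|^{2/\ell}$ for a generator $\tau$
of $\cO(\ell K_X)$, and $v=0$.

Conversely, let $\mu$ and $v$ be given. By (i) the germ is of klt type, hence
rational. The equations $\sum_ib_i\,E_i\cdot\Gamma=-K_Y\cdot\Gamma$, one for
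each contracted curve $\Gamma$, have integer coefficients and finitely many
unknowns $b_i$. By Lemma~\ref{lem:numerical} they have a real solution, so they
have a rational solution $B'$. By Lemma~\ref{lem:descent} a multiple
$\ell(K_Y+B')$ is trivial after shrinking $U$. Restricting to $Y\setminus E$,
we find that $K^\ell_{U^{\reg}}$ is trivial. So $(X,x)$ is $\QQ$-Gorenstein and
of klt type, that is, log terminal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}(i),(ii)]
Write $\omega=\ddbar u$ near $x$, with $u\leq0$ bounded, and let
$\mu=e^{-Au}\omega^n$. This has finite mass near $x$ by Lemma~\ref{lem:CLN},
and $Rc(\mu)=Rc(\omega)+A\omega\geq0$. In case (ii) we also have
$Rc(\mu)\leq\ddbar(2Au)$. Now apply Theorem~\ref{thm:volume}.
\end{proof}

\begin{rem}
Using $e^{-f-Au}\omega^n$ instead, we can replace $Rc(\omega)$ in
Theorem~\ref{thm:bounded}(i),(ii) by $Rc(\omega)+\ddbar f$, for any smooth $f$
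on $X^{\reg}$ which is locally bounded on $X$. This covers K\"ahler-Ricci
solitons with locally bounded soliton potential.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:EGZ}]
By Theorem~\ref{thm:bounded}, $X$ is log terminal. Let $\tau$ generate
$\cO(\ell K_X)$ near $x$, and let $u$ be a bounded potential. Then
$e^{\lambda u}\omega^n=e^h|\tau|^{2/\ell}$ with $h$ pluriharmonic on
$U^{\reg}$. As $h$ and $-h$ are psh, $h$ extends to a pluriharmonic function on
$Y$, which is constant on $\pi^{-1}(x)$. Its local pluriharmonic conjugates can
be normalized to vanish on $\pi^{-1}(x)$, and then they glue near this fiber.
So $h$ is the real part of a holomorphic function near $x$, which we absorb
into $\tau$. We obtain $(\ddbar u)^n=e^{-\lambda u}|\tau|^{2/\ell}$, and this
holds across $X^{\sing}$ since neither side charges it. As $X$ is log terminal,
the last assertion is now \cite[Corollary 1.2]{GSS}.
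\end{proof}

\section{Metrics without bounded potentials}\label{sec:free}

Our aim here is to prove Theorem~\ref{thm:free}. We use the canonical
modification \cite[Theorem 1.16]{Fuj1}: there is a projective bimeromorphic
morphism $\rho:X'\to U$, biholomorphic over $U^{\reg}$, such that $X'$ has
canonical singularities and $K_{X'}$ is $\rho$-ample.

\begin{lem}\label{lem:canonical}
Let $\mu$ be a volume form on $U^{\reg}$ with $Rc(\mu)\geq0$. After shrinking
$U$, locally on $X'$ we have $\mu=e^{-u}|\tau|^{2/\ell}$, where $u$ is psh and
$\tau$ generates $\cO(\ell K_{X'})$.
\end{lem}

\begin{proof}
After shrinking $U$, some $\ell K_{X'}$ is Cartier and generated by global
sections. Each nonzero section $\tau$ restricts to a holomorphic section over
$U^{\reg}$. Apply \eqref{eq:psi} to it, and take $u=\psi\circ\rho$ on the open
set $\{\tau\neq0\}$.
\end{proof}

We will twice work in the following \emph{adapted coordinates}. Suppose that an
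analytic subset $Z$ of a variety is smooth of dimension $d<n$ at a point. We
embed a neighborhood of this point as a closed subvariety of the ball
$\{|\zeta|<3\}\subset\CC^N$, with $\zeta=(w,z)\in\CC^d\times\CC^{N-d}$, so that
the point is the origin and $Z=\{z=0\}$. Let $U_r$ be the part of the variety
where $|\zeta|<r$, and let $\beta=\ddbar|w|^2$. Fix a cutoff function
$\eta=\eta_1(w)\eta_2(z)$, where each $\eta_i\geq0$ equals $1$ on the unit ball
and is supported in the ball of radius $5/4$. Since
$dw_j\wedge\beta^d=d\bar w_j\wedge\beta^d=0$, we have
\begin{equation}\label{eq:cutoff}
\operatorname{supp}(\ddbar\eta\wedge\beta^d)\subset\{|z|\geq1\}.
\end{equation}

\subsection{Positive Ricci curvature}
The main point is the following local finiteness statement.

\begin{prop}\label{prop:finite}
Let $W$ be a normal variety of dimension $n$, let $\tau$ generate
$\cO(\ell K_W)$, and put $\mu_0=|\tau|^{2/\ell}$. Let $u$ be psh on $W$, and
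smooth outside a nowhere dense analytic set $\Sigma\supset W^{\sing}$. If
\[
(\ddbar u)^n\geq\mu:=e^{-u}\mu_0\quad\text{on }W\setminus\Sigma,
\]
then $\mu$ is locally finite on $W$.
\end{prop}

The idea is that near the set $Z$ where $\mu$ has infinite mass, $\ddbar u$
must mostly be very large in some direction along $Z$. This improves the
constant in H\"ormander's estimate, and makes the logarithm of a weighted
Bergman kernel more subharmonic along $Z$ than its size allows.

\begin{proof}
Write $\omega_u=\ddbar u$. The set $Z$ of points near which $\mu$ is not finite
is the zero set of $\cI(\mu)$, so it is an analytic subset of $\Sigma$ by
Lemma~\ref{lem:open}. Suppose that it is nonempty, and take adapted coordinates
at a smooth point of $Z$. After adding a constant to $u$ and rescaling $\tau$,
we may assume that $u\leq-1$ on $U_2$. Integrals are over $U_1\setminus\Sigma$
unless we indicate otherwise.

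\smallskip
\emph{Step 1.} We claim that $U_1\setminus\Sigma$ has a subset $G$ with
\begin{equation}\label{eq:G}
\mu(U_1\setminus G)<\infty,\qquad\int_G\omega_u^{n-d}\wedge\beta^d<\infty.
\end{equation}
By the Nullstellensatz and Lemma~\ref{lem:open}, there are $p,\kappa>0$ such
that $\int|z|^{2p}e^{-\kappa u}\mu<\infty$. Let $M=p/\kappa$ and
$G=\{u>M\log|z|^2\}$. Outside $G$ we have $|z|^{2p}e^{-\kappa u}\geq1$, which
gives the first bound. For the second, let $v_s=\max(u,M\log|z|^2,-s)$.
Integration by parts on a resolution $Y$ of $U_2$ gives
\[
\int_Y\eta\,(\ddbar v_s)^{n-d}\wedge\beta^d
=\int_Yv_s\,\ddbar\eta\wedge(\ddbar v_s)^{n-d-1}\wedge\beta^d.
\]
For large $s$ the function $v_s$ is independent of $s$ on $\{|z|>1/2\}$, so by
\eqref{eq:cutoff} the right side is independent of $s$. Since $v_s=u$ on the
open set $G\cap\{u>-s\}$, letting $s\to\infty$ proves \eqref{eq:G}.

If $d=0$, then \eqref{eq:G} and $\mu\leq\omega_u^n$ give $\mu(U_1)<\infty$, a
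contradiction. So $d\geq1$. Fix $\delta=(100nd)^{-1}$, let $\Lambda$ be large,
and put
\[
\epsilon=e^{-8\delta\Lambda}\leq\tfrac14,\qquad
\nu=e^{\epsilon u-\Lambda|\zeta|^2}\mu,\qquad
\Theta=Rc(\nu)=(1-\epsilon)\omega_u+\Lambda\ddbar|\zeta|^2.
\]
Let $H=\cO(U_1)\cap L^2(\nu)$, and for $a\in Z\cap U_1$ let $\cB(a)$ be the
squared norm of the evaluation functional $e_a\in H^*$. From now on $a\in Z$
satisfies $|a|\leq1/2$, and constants $C$ are independent of $a$ and $\Lambda$.
Cover $\overline{U_{3/4}}$ by finitely many small open sets on which
$|\zeta|^2$ varies by at most $\delta$. Then \eqref{eq:submean} gives
\begin{equation}\label{eq:sup}
\sup_{U_{3/4}}|f|^2e^{-\Lambda|\zeta|^2}
\leq Ce^{\delta\Lambda}\int|f|^2e^{-\Lambda|\zeta|^2}\mu_0,
\qquad f\in\cO(U_1).
\end{equation}
We have $\nu\geq e^{-\Lambda|\zeta|^2}\mu_0$, while
$\int\nu\leq C\epsilon^{-n}$ by Lemma~\ref{lem:CLN}. In particular $1\in H$,
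and
\begin{equation}\label{eq:kernel}
-8n\delta\Lambda-C\leq\log\cB(a)\leq\Lambda|a|^2+\delta\Lambda+C.
\end{equation}
Let $k\in H$ be a unit vector with $|k(a)|^2=\cB(a)$. It is orthogonal to all
functions in $H$ that vanish at $a$.

\smallskip
\emph{Step 2.} We claim that
\begin{equation}\label{eq:ksmall}
\sup_{U_{3/4}}|k|^2e^{-\Lambda|\zeta|^2}\leq Ce^{-\delta\Lambda}.
\end{equation}
Let $\chi=|u|^{-1/4}e^{\epsilon u}\leq1$, and
$\nu'=\chi^{-1}\nu=|u|^{1/4}e^{-\Lambda|\zeta|^2}\mu$. A holomorphic function
$f\in L^2(\nu')$ lies in $H$ and in $L^2(\mu)$, so it vanishes on $Z$. Hence
$\int f\,\overline{\chi k}\,\nu'=\int f\bar k\,\nu=0$. Also
\[
I:=\int|\chi k|^2\nu'=\int\chi|k|^2\nu\leq1,
\]
so Lemma~\ref{lem:hormander} applies to $\chi k$ and $\nu'$, on each component
of $U_1$. We have
\[
Rc(\nu')>-\tfrac14\ddbar\log(-u)
\geq\frac{\ii\partial u\wedge\bar\partial u}{4u^2},\qquad
\bar\partial\chi=\chi\Big(\frac1{4|u|}+\epsilon\Big)\bar\partial u,
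\]
and therefore
\[
I\leq\int\Big(\frac12+2\epsilon|u|\Big)^2\chi|k|^2\nu
\leq\frac I2+8\int\epsilon^2u^2\chi|k|^2\nu.
\]
Since $\epsilon^2u^2\chi=\epsilon^{1/4}|\epsilon u|^{7/4}e^{-|\epsilon u|}
\leq\epsilon^{1/4}$, we get $I\leq16\epsilon^{1/4}=16e^{-2\delta\Lambda}$.
Finally $\chi\nu\geq e^{-\Lambda|\zeta|^2}\mu_0$, because
$|u|^{-1/4}e^{(1-2\epsilon)|u|}\geq1$. So \eqref{eq:ksmall} follows from
\eqref{eq:sup}.

\smallskip
\emph{Step 3.} We claim that for large $\Lambda$,
\begin{equation}\label{eq:variance}
\sum_{j=1}^d\|(w_j-a_j)k\|_H^2\leq\frac{d-\frac12}{\Lambda}.
\end{equation}
For $f\in H$ and $1\leq j\leq N$ we have $(\zeta_j-a_j)f\perp k$. This says
that $\overline{(\zeta_j-a_j)}\,k$ is orthogonal to $H$, and so by
Lemma~\ref{lem:hormander}
\begin{equation}\label{eq:coordinate}
\int|\zeta_j-a_j|^2|k|^2\nu\leq\int|d\zeta_j|_\Theta^2|k|^2\nu
\leq\frac1\Lambda.
\end{equation}
In particular the probability measure $P=|k|^2\nu$ satisfies
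$P(U_1\setminus U_{3/4})\leq16N/\Lambda$.

Let $\gamma_1\geq\dots\geq\gamma_d\geq0$ be the largest $d$ eigenvalues of
$\beta$ with respect to $\omega_u$. The others vanish. On the set
$S=\{\gamma_d>(8\Lambda)^{-1}\}\subset U_1\setminus\Sigma$ we have
$\mu\leq\omega_u^n\leq C\Lambda^d\omega_u^{n-d}\wedge\beta^d$, so
$\mu(S)\leq C\Lambda^d$ by \eqref{eq:G}. Together with \eqref{eq:ksmall} this
gives
\[
P(S)\leq\frac{16N}{\Lambda}+C\Lambda^de^{-\delta\Lambda}\leq\frac14
\]
for large $\Lambda$. As $\Theta\geq\frac12\omega_u+\Lambda\beta$, we have
\[
\sum_{j=1}^d|dw_j|^2_\Theta=\tr_\Theta\beta
\leq\sum_{j=1}^d\frac{\gamma_j}{\frac12+\Lambda\gamma_j}.
\]
This is at most $d/\Lambda$ everywhere, and outside $S$ it is at most
$(d-1)/\Lambda+2\gamma_d\leq(d-\frac34)/\Lambda$. Summing the first inequality
of \eqref{eq:coordinate} over $j\leq d$ now proves \eqref{eq:variance}.

\smallskip
\emph{Step 4.} The map $a\mapsto e_a$ is holomorphic along $Z$ and nowhere
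zero, so
\[
\frac{\partial^2\log\cB}{\partial a_j\partial\bar a_j}
=\frac{\operatorname{dist}(\partial_je_a,\CC e_a)^2}{\|e_a\|^2}
=\sup_{0\neq f\in H,\ f(a)=0}\frac{|\partial_jf(a)|^2}{\cB(a)\|f\|_H^2}
\geq\frac{1}{\|(w_j-a_j)k\|_H^2}.
\]
Here $\partial_j$ is the derivative in $w_j$ along $Z$, and we took
$f=(w_j-a_j)k$. By \eqref{eq:variance} and the Cauchy-Schwarz inequality,
\[
\sum_{j=1}^d\frac{\partial^2\log\cB}{\partial a_j\partial\bar a_j}
\geq\frac{d^2\Lambda}{d-\frac12}\geq\Big(d+\frac12\Big)\Lambda.
\]
Thus $\log\cB(a)-(1+\frac1{2d})\Lambda|a|^2$ is subharmonic on the ball
$|a|\leq1/2$ of $Z$. We compare its value at the center with its boundary
values, using \eqref{eq:kernel}:
\[
-8n\delta\Lambda-C\leq\delta\Lambda-\frac{\Lambda}{8d}+C.
\]
Since $(8n+1)\delta<\frac1{8d}$, this fails for large $\Lambda$. So $Z$ is
empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}(i)]
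By scaling we may assume $\lambda=1$. Apply Lemma~\ref{lem:canonical} to
$\mu=\omega^n$. Outside $\rho^{-1}(U^{\sing})$ the function $u$ is smooth, and
$\ddbar u=Rc(\omega)\geq\omega$, so $(\ddbar u)^n\geq\mu$. By
Proposition~\ref{prop:finite}, $\mu$ is locally finite on $X'$. As $\rho$ is
proper, $\omega$ has finite volume near $x$, and $(X,x)$ is of klt type by
Theorem~\ref{thm:volume}(i).

Now let $Rc(\omega)=\omega$. If $\omega=\ddbar\varphi$ on $U^{\reg}$, then
$\varphi$ is psh, and we may assume that $\varphi\leq0$. The volume form
$e^{\varphi}\omega^n$ has $Rc=0$, and has finite mass near $x$ by
Lemma~\ref{lem:CLN}. So $(X,x)$ is log terminal by
Theorem~\ref{thm:volume}(ii). Conversely, if $\tau$ generates $\cO(\ell K_X)$
near $x$, then $\log(|\tau|^{2/\ell}/\omega^n)$ is a potential for $\omega$.
\end{proof}

\subsection{Ricci flat metrics}
Suppose now that $Rc(\omega)=0$. Let $\pi:Y\to U$ be any resolution, and let
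$B=\sum b_iE_i$ be given by Lemma~\ref{lem:numerical}, with $\mu=\omega^n$ and
$v=0$.

\begin{lem}\label{lem:coefficients}
We have $b_i\leq1$ for all $i$. If $b_i=1$, then $\dim\pi(E_i)\geq2$.
\end{lem}

\begin{proof}
Suppose that $b=b_i\geq1$, and let $Z=\pi(E_i)$ have dimension $d\leq n-2$.
Choose a point $y\in E_i$, on no other component of $E$, such that $Z$ is
smooth at $\pi(y)$ and $E_i\to Z$ is a submersion at $y$. We shrink $U$ around
$\pi(y)$, so that $Y$ has a K\"ahler form $\omega_Y$.

We first find a closed positive $(1,1)$-current $T$ on $Y$ with $T\geq\omega$
on $Y\setminus E$. We may assume that there is a finite proper surjection $p$
from $U$ to a polydisc in $\CC^n$. The closed positive current $p_*\omega$ is
defined outside the analytic set $p(U^{\sing})$, which has codimension at least
two. By \cite{Har} it extends as a closed positive current, and so equals
$\ddbar\Phi$ for a psh function $\Phi$. We have $\omega\leq p^*p_*\omega$
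outside a nowhere dense analytic set, so we can take
$T=\ddbar(\Phi\circ p\circ\pi)$.

Take adapted coordinates at $\pi(y)$, and let $g=\log|z|^2$. The functions
$g_s=\log(|z|^2+e^{-s})$, for $s\geq1$, are smooth and psh on $Y$. On the
support of $\eta$ we have $|g_s|\leq Cs$, and $|g_s|\leq C$ where $|z|\geq1$.
Moving $\ddbar$ from $g_s$ onto $\eta$, and using \eqref{eq:cutoff} in the
second case, we obtain
\begin{align}
\int_Y\eta\,T\wedge\ddbar g_s\wedge\omega_Y^{n-2}&\leq Cs,\label{eq:base}\\
\int_Y\eta\,T\wedge\ddbar g_s\wedge\beta^d\wedge\omega_Y^{n-2-d}&\leq C.
\label{eq:fiber}
\end{align}

After moving $y$ slightly along $E_i$, we can choose coordinates
$y_1,\dots,y_n$ on a small polydisc $Q\Subset\pi^{-1}(U_1)$ around $y$ with the
following properties. The divisor $E_i$ is $\{y_1=0\}$, the last $d$
coordinates are the $w_j$, and $g=r\log|y_1|^2+h$, where $r\geq1$ and $h$ is
smooth with oscillation less than $1/4$. If $Q$ is small, then
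$\alpha_1=\partial g$ and $\alpha_j=dy_j$, for $j\geq2$, form a coframe on
$Q\setminus E_i$, and $\nu=\prod_j\ii\alpha_j\wedge\bar\alpha_j$ is comparable
to $|y_1|^{-2}dV$. For large integers $s$ let $Q_s=Q\cap\{-s-1<g<-s\}$, so that
$\nu(Q_s)\geq c>0$. Write
$\omega=\ii\sum\omega_{j\bar k}\,\alpha_j\wedge\bar\alpha_k$, and put
\[
I_j(s)=\int_{Q_s}\omega_{j\bar j}\,\nu
=\int_{Q_s}\omega\wedge\prod_{l\neq j}\ii\alpha_l\wedge\bar\alpha_l.
\]
Then $\sum_sI_1(s)\leq C\int_QT\wedge\omega_Y^{n-1}<\infty$. On $Q_s$ we have
$\ii\alpha_1\wedge\bar\alpha_1\leq C\ddbar g_s$. So \eqref{eq:fiber} gives
$I_j(s)\leq C$ for $2\leq j\leq n-d$, and \eqref{eq:base} gives
$I_j(s)\leq Cs$ for $j>n-d$.

On the other hand,
$\det(\omega_{j\bar k})\geq c|y_1|^{2-2b}\geq c'e^{(b-1)s/r}$ on $Q_s$. By the
inequalities of Hadamard and H\"older,
\[
c''e^{(b-1)s/r}\leq\Big(\int_{Q_s}\det(\omega_{j\bar k})^{1/n}\,\nu\Big)^n
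\leq\prod_{j=1}^nI_j(s)\leq Cs^dI_1(s).
\]
Hence $\sum_ss^{-d}e^{(b-1)s/r}<\infty$, which forces $b=1$ and $d\geq2$.
\end{proof}

Since $X$ need not have rational singularities, we cannot apply
Lemma~\ref{lem:descent} to $\pi$. We use instead the following case of
Fujino's freeness theorem.

\begin{thm}[\cite{Fuj2,Gon}]\label{thm:abundance}
Let $\rho:X'\to U$ be projective, and let $(X',\Delta')$ be a log canonical
pair with $K_{X'}+\Delta'$ $\QQ$-Cartier and of degree zero on all contracted
curves. Then a positive multiple of $K_{X'}+\Delta'$ is $\rho$-generated over a
neighborhood of $x$.
\end{thm}

Indeed, \cite[Theorem 1.4]{Fuj2} gives this conclusion whenever
$K_{X'}+\Delta'$ is $\rho$-nef and $\rho$-log abundant. To check log abundance,
pass to a dlt blow-up \cite{Fuj1}. By adjunction, the general fibers of each
stratum over its image in $U$ are projective log canonical pairs with
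numerically trivial log canonical class. This class is torsion by Gongyo's
theorem~\cite{Gon}, so its Kodaira and numerical dimensions are both zero.

\begin{proof}[Proof of Theorem~\ref{thm:free}(ii)]
Choose a resolution of the form $\pi=\rho\circ q$, where $\rho:X'\to U$ is the
canonical modification and $q:Y\to X'$. By Lemmas~\ref{lem:numerical},
\ref{lem:coefficients} and \ref{lem:canonical} respectively, we have
\begin{itemize}
\item $(K_Y+B)\cdot\Gamma=0$ for all curves $\Gamma$ contracted by $\pi$,
\item $b_i\leq1$ for all $i$,
\item $b_i\geq0$ if $E_i$ is not $q$-exceptional.
\end{itemize}
These conditions define a nonempty rational polyhedron, so they also hold for
some $\QQ$-divisor $B'=\sum b_i'E_i$. The singularities of $X'$ are rational,
so we can apply Lemma~\ref{lem:descent} to $q$ at each point of the compact set
$\rho^{-1}(x)$. After shrinking $U$, we find that a multiple of $K_Y+B'$ is
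trivial locally over $X'$. Thus, with $\Delta'=q_*B'\geq0$, the divisor
$K_{X'}+\Delta'$ is $\QQ$-Cartier, and $K_Y+B'=q^*(K_{X'}+\Delta')$. So
$(X',\Delta')$ satisfies the hypotheses of Theorem~\ref{thm:abundance}.

We obtain a section $\tau$ of some $\ell(K_{X'}+\Delta')$ which is nonzero at
a point of $\rho^{-1}(x)$. This fiber is connected and projective, and the
bundle has degree zero on its curves, so $\tau$ has no zeros on or near the
fiber. Restricting to $U^{\reg}$ shows that $\ell K_X$ is Cartier near $x$,
with generator $\tau$.

The function $\log(\omega^n/|\tau|^{2/\ell})$ is pluriharmonic on the regular
set, and hence bounded near $x$. So $(X,x)$ is log terminal if and only if
$\omega$ has finite volume near $x$. Moreover on any resolution the discrepancy
of $E_i$ is $-b_i$, so $X$ is log canonical by Lemma~\ref{lem:coefficients}.
Each log canonical center is the image of a stratum of $\sum_{b_i=1}E_i$. After
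blowing up this stratum it is the image of a divisor with $b_i=1$, and the same
lemma shows that it has dimension at least two.
\end{proof}

\section{Converse statements and examples}\label{sec:examples}

\begin{proof}[Proof of the converse in Theorem~\ref{thm:bounded}]
We may assume that $X$ is normal and projective. Let $L$ be very ample, with a
Fubini-Study metric of curvature $\theta$. Choose $m$ such that
\eqref{eq:model} has finite mass near $x$, and such that $mK_X$ is Cartier near
$x$ in the log terminal case. Let $s_j$ be global generators of
$\cO(-mK_X)\otimes L^k$ for large $k$. Using the metric on $L$, they define a
volume form $\mu_1=(\sum|s_j|^2)^{-1/m}$ on $X^{\reg}$. Up to a smooth positive
factor, it has the form \eqref{eq:model} near every point. So $\cI(\mu_1)$ is
coherent, and it is trivial at $x$. Choose a section $f$ of
$\cI(\mu_1)\otimes L^{k'}$ with $f(x)\neq0$, and let $\mu=e^h|f|^2\mu_1$. We
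can choose the smooth function $h$ on $X$ so that near $x$ we have
$Rc(\mu)\geq0$, and $Rc(\mu)=0$ in the log terminal case.

On a resolution, $\mu$ has an integrable density $e^{\psi^+-\psi^-}$, where
$\psi^\pm$ are quasi-psh with analytic singularities. This density is then in
$L^p$ for some $p>1$. By \cite{EGZ} there are $c>0$ and a bounded
$\theta$-psh function $\varphi$ with $(\theta+\ddbar\varphi)^n=c\mu$. By the
Laplacian estimate \cite[Theorem B.1]{BBEGZ} and the Evans-Krylov theory,
$\omega=\theta+\ddbar\varphi$ is a smooth K\"ahler metric on
$X^{\reg}\cap\{f\neq0\}$, and there $Rc(\omega)=Rc(\mu)$.
\end{proof}

This argument needs a compactification, and we do not claim the converse for
non-algebraic germs. Our first example shows that Question~\ref{question}
cannot be settled by verifying the hypotheses of \cite{HS}.

\begin{example}\label{ex:domination}
On $X=(\CC^2/\pm1)\times\CC$, with coordinates $(z,w)$, let
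$u=|z|^{4/3}(1+|w|^2)^{2/3}$. For $z\neq0$ the form $\ddbar u$ is the pullback
of the Ricci flat conifold metric \cite{CdlO} under the local biholomorphism
$(z,w)\mapsto z\otimes(1,w)$. So it is a Ricci flat K\"ahler metric on
$X^{\reg}$ with bounded local potentials. Since $u_{w\bar w}\to0$ as $z\to0$,
it dominates no smooth K\"ahler metric near a singular point.
\end{example}

The remaining examples show that Theorem~\ref{thm:free} is sharp.

\begin{example}[$\lambda>0$]
Let $Y$ be the smooth toric Fano fourfold of Voskresenskii-Klyachko~\cite{VK},
whose fan has rays $\pm e_0,\dots,\pm e_4$, where $e_1,\dots,e_4$ is a lattice
basis and $\sum e_i=0$. It is centrally symmetric, and hence K\"ahler-Einstein
by \cite{WZ}. The primitive relation $e_0+e_1+e_2=(-e_3)+(-e_4)$ gives a small
extremal contraction $Y\to X$, and the metric restricts to $X^{\reg}$. If $K_X$
were $\QQ$-Cartier, then $K_Y$ would be its pullback. This is impossible
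because $-K_Y$ is ample.
\end{example}

\begin{example}[$\lambda=0$]
Let $D$ be an elliptic curve. On the total space of a negative line bundle over
$D$, choose a Hermitian norm such that $s=-\log|\xi|^2$ satisfies
$\ddbar s=-\omega_D$, for a flat metric $\omega_D$. Let $S$ be the normal
surface obtained from $\{|\xi|<1\}$ by contracting the zero section to a point
$o$. Let $F$ be the local solution of $F'F''=-F$ with $F(0)=F'(0)=1$, and put
$v=F(w_1+\bar w_1-|w_2|^2)$ on a small ball $\mathbb{B}\subset\CC^2$. Then
$v>0$, $-v$ is strictly psh, and $\det(-v_{j\bar k})=-F'F''=v$. On the regular
set of $X=S\times\mathbb{B}$ consider the Pogorelov-type potential
$u=-s^{3/4}v^{1/4}$. With $\gamma=\partial s/s-\partial v/v$ we compute
\[
\omega:=\ddbar u=|u|\Big(\frac{3\omega_D}{4s}-\frac{\ddbar v}{4v}
+\frac3{16}\ii\gamma\wedge\bar\gamma\Big)>0.
\]
Since $u^4=s^3v$, it follows that
\[
\omega^4=c\,v^{-1}(\ddbar v)^2\wedge\omega_D\wedge
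\ii\partial s\wedge\bar\partial s
=c'\Big|dw_1\wedge dw_2\wedge dy\wedge\frac{d\xi}{\xi}\Big|^2,
\]
where $y$ is a flat coordinate on $D$ and $\xi$ is a local fiber coordinate. So
$\omega$ is Ricci flat, while $\{o\}\times\mathbb{B}$ is a two-dimensional log
canonical center. Products with $\CC^{n-4}$ give examples that are not log
terminal in all dimensions $n\geq4$.
\end{example}

\begin{example}[$\lambda<0$]
Let $x$ be any point of a normal projective variety $X$, and let
$\rho:X'\to X$ be the canonical modification. Let $D$ be the pullback of a
general, sufficiently ample divisor on $X$, which does not contain $x$. Then
$(X',\frac12D)$ is klt, and $K_{X'}+\frac12D$ is ample. By
\cite[Section 7]{EGZ} there is a K\"ahler metric with $Rc(\omega)=-\omega$ on
$(X')^{\reg}\setminus D$. It restricts to the regular set of a neighborhood of
$x$.
\end{example}

\end{document}
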